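\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{figure}{section}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\tTh}{\widetilde{\Theta}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\sol}{\mathtt{sol}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\alg}{\textsf{pruneAndSample}}
\newcommand{\mypar}[1]{\medskip\noindent\textbf{#1}}

\title{Tight Bounds for Streaming Set Cover\\ in a Given Number of Passes}
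\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the space needed to approximate Set Cover in $p$ passes over a
stream, up to polylogarithmic factors. For $n$ elements and $m\ge n$ sets,
finding an $\alpha$-approximate cover takes
\[
  \tTh\Bigl(m\alpha\,\bigl(n/\alpha^{p+1}\bigr)^{1/\lceil p/2\rceil}\Bigr)
\]
bits, for every $\alpha$ from $\lceil p/2\rceil+1$ up to roughly
$n^{1/(p+1)}$. For fixed $p$ and a logarithmic approximation factor this is
$\tTh(mn^{1/\lceil p/2\rceil})$, while the best previous lower bound, due to
Assadi and Sundaresan, was $\tOm(mn^{1/p})$. In this regime two passes are no
better than one, and the algorithm of Har-Peled, Indyk, Mahabadi and Vakilian,
which uses $2/\delta$ passes and $\tO(mn^\delta)$ space, has exactly the right
exponent.

We also give tight bounds for estimating the size of the optimal cover, and for
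small approximation factors. For fixed $p$ and fixed non-integer $\alpha>1$,
both finding and estimating take
$\tTh(mn^{1/\min\{\lfloor\alpha\rfloor,\lceil p/2\rceil\}})$ bits.
\end{abstract}

\section{Introduction}

An instance of Set Cover consists of a ground set $[n]=\{1,\dots,n\}$ and a
family $\cF$ of $m\ge n$ subsets whose union is $[n]$. A \emph{cover} is a
subfamily with the same union, and $\opt$ denotes the smallest size of a cover.
In the streaming version \cite{SG09}, the sets arrive one at a time in an
arbitrary order, and the algorithm may scan them $p$ times. We count its memory
in bits and do not restrict its running time.

Two tasks have been studied. To \emph{find} an $\alpha$-approximate cover is to
output the indices of a cover of size at most $\alpha\cdot\opt$. To
\emph{estimate} the optimum within $\alpha$ is to output a number in
$[\opt,\alpha\cdot\opt]$. Algorithms may be randomized, and must succeed with
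probability at least $2/3$. Figure~\ref{fig:table} lists the known bounds and
the new ones.\footnote{The symbols $\tO$, $\tOm$ and $\tTh$ suppress factors
polylogarithmic in $m$ and $n$. Logarithms are binary.}

\begin{figure}[t]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
\textbf{Result}&\textbf{Task}&\textbf{Approximation}&\textbf{Passes}&\textbf{Space}\\
\hline\hline
\cite{CW16}&find&$(p+1)n^{1/(p+1)}$&$p$&$\tO(n)$\\ \hline
\cite{HIMV16}&find&$O(\rho/\delta)$&$2/\delta$&$\tO(mn^\delta)$\\ \hline
\cite{AKL16}&find&$\alpha$&$1$&$\tTh(mn/\alpha)$\\
&estimate&$\alpha$&$1$&$\tTh(mn/\alpha^2)$\\ \hline
\cite{Ass17}&find&$q+\eps$&$2q+1$&$\tO(mn^{1/q}/\eps^2)$\\
&estimate&$\alpha$&$p$&$\tOm(mn^{1/\alpha}/p)$\\ \hline
\cite{AS26}&estimate&$\alpha$&$p$&$\tOm(my^{1/p})$\\
&estimate&$\alpha$&$O(p)$&$\tO(my^{1/p})$\\
\hline\hline
Theorem~\ref{thm:tight}&find&$\alpha$&$p$&$\tTh(m\alpha y^{1/t})$\\
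&estimate&$\alpha$&$p$&$\tTh\bigl(m\min\{y,\ \alpha(y/\alpha)^{1/t}\}\bigr)$\\ \hline
Theorem~\ref{thm:small}&find&$q+\eps$&$2q-1$&$\tO(mn^{1/q}/\eps)$\\
&estimate&below $q+1$&$p$&$\tOm(mn^{1/q}/p)$\\ \hline
\end{tabular}
\caption{Earlier and new bounds. Here $t=\lceil p/2\rceil$,
$y=n/\alpha^{p+1}$, $q$ is an integer, and $\rho$ is the approximation factor of
an offline solver. The ranges of the parameters are given in the theorems.}
\label{fig:table}
\end{figure}

\mypar{Related work.}
Saha and Getoor \cite{SG09} introduced the streaming problem. For space
$\tO(n)$, the best approximation factor in $p$ passes is about $n^{1/(p+1)}$.
This was shown by Emek and Ros\'en \cite{ER14} for $p=1$, and by Chakrabarti and
Wirth \cite{CW16} in general.

Better approximations need more memory. Improving on Demaine et al.\
\cite{DIMV14}, Har-Peled, Indyk, Mahabadi and Vakilian \cite{HIMV16} obtained an
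$O(\rho/\delta)$-approximation in $2/\delta$ passes and $\tO(mn^\delta)$ space.
They noted that it matches a lower bound of Nisan \cite{Nis02} when
$\delta=\Theta(1/\log n)$, and conjectured that the whole tradeoff is tight for
low approximation factors. Polynomial-time algorithms with better ratios and
$O(1/\delta)$ passes appear in \cite{BEM17,IMRUVY17}. Assadi, Khanna and Li
\cite{AKL16} resolved the case of one pass. Assadi \cite{Ass17} proved that
$\tOm(mn^{1/\alpha})$ space is needed for $\alpha=o(\log n/\log\log n)$, even
with polylogarithmically many passes.

The closest work is that of Assadi and Sundaresan \cite{AS26}. They proved that
$p$ passes require $\tOm(\frac m\alpha(n/\alpha)^{1/p})$ space, and that this
much space suffices with $O(p)$ passes. This confirms the conjecture of
\cite{HIMV16} up to a constant factor in the number of passes. Since $p$ appears
in the exponent, the constant leaves a polynomial gap in the space for every
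fixed $p\ge2$. For example, the two-pass complexity of a logarithmic
approximation was only known to lie between $m\sqrt n$ and $mn$.

\subsection{Our results}

We address the following questions.
\begin{enumerate}
\item[(A)] How much space is needed with exactly $p$ passes? In particular, the
algorithm of \cite{HIMV16} spends two passes on each iteration. Would one do?
\item[(B)] In one pass, finding a cover is harder than estimating its size. How
do the two tasks compare with more passes?
\item[(C)] What happens when the approximation factor is small compared to $p$?
\end{enumerate}

Our main result, Theorem~\ref{thm:tight}, answers (A). Let $t=\lceil p/2\rceil$,
and suppose that $t+1\le\alpha\le\frac cp(n/\log m)^{1/(p+1)}$, where $c>0$ is an
absolute constant. Then the space complexity of finding an $\alpha$-approximate
cover in $p$ passes is
\[
  \tTh\Bigl(\frac m\alpha\, n^{1/t}\Bigr)\quad\text{if } p=2t-1,
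  \qquad\qquad
  \tTh\Bigl(\frac m\alpha\Bigl(\frac n\alpha\Bigr)^{1/t}\Bigr)\quad\text{if } p=2t.
\]
The upper bound saves one pass and a factor of $\alpha$ in space over
\cite{HIMV16}. The main contribution is the lower bound, which shows that nothing
more can be saved. It holds for all $\alpha\ge1$ up to the stated limit. For
polylogarithmic $\alpha$ it gives $\tOm(mn)$ for two passes, $\tOm(m\sqrt n)$ for
three or four, and so on.

For (B), put $y=n/\alpha^{p+1}$. For fixed $p$ and the same range of $\alpha$,
estimation takes $\tTh(m\min\{y,\alpha(y/\alpha)^{1/t}\})$ bits, whereas the
bound of \cite{AS26} is $\tOm(my^{1/p})$. Thus estimating is cheaper than finding
by a factor of $\alpha^{1/t}$ as long as $\alpha\le n^{1/(p+2)}$. Beyond that
point its cost is $\tTh(my)$, which falls to about $m$ as $\alpha$ approaches
$n^{1/(p+1)}$. The cost of finding stays above $m\alpha$, and then drops abruptly
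to the $\tO(n)$ of \cite{CW16}.

For (C), let $q\le t$ be an integer. Theorem~\ref{thm:small} shows that both
tasks take $\tTh(mn^{1/q})$ bits for $\alpha$ between $q+1/\polylog n$ and $q+1$
(exclusive), when $p$ is polylogarithmic and $q$ is at most a small multiple of
$\log(n/\log m)$. So the exponent is a step function of $\alpha$.

A few boundary cases remain open. We do not determine the complexity when
$\alpha$ is exactly an integer in $\{2,\dots,t\}$, or in the polylogarithmic
window between the top of our range and $(p+1)n^{1/(p+1)}$. For estimation with
growing $p$ and $\alpha$ above roughly $n^{1/(p+2)}$, our bounds may differ by a
factor $p^{O(p)}$.

\mypar{Our techniques: Two ways to use a pass.}
Suppose that the memory is about $mB$. Taking every set that covers many new
elements, as in \cite{CW16}, shrinks the uncovered set by a factor of about
$\alpha$ in one pass. Solving the problem on a sample of the elements, as in
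\cite{DIMV14,HIMV16,Ass17}, shrinks it by a factor of about $\alpha B$. However,
sampling yields only the names of the chosen sets, and a further pass is needed
to learn what they leave uncovered. Our algorithm schedules these two known steps
in the best order.

\mypar{Lower bounds.}
The outline of the hard instance comes from \cite{AS26}. There is a hidden chain
of random sets $[n]=U_0\supseteq U_1\supseteq\cdots$. The $j$th block of the
stream, counted from the end, consists of sets that look random and have density
about $1/\alpha$. One of them is planted so as to cover $U_{j-1}\setminus U_j$.

In \cite{AS26}, every step of the chain shrinks the universe by $\alpha B$, so
that a sample of one level misses the next. We show that it is enough for every
\emph{two} consecutive steps to shrink it by $\alpha B$. A sample of $U_{j-2}$
may now identify the planted set of block $j$. But that sample misses $U_j$, so
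it reveals almost nothing about which elements the planted set leaves uncovered.
The algorithm still advances by only one level per pass, and the chain can be
twice as long.

Because the name of the next planted set can leak early, we do not reduce from
pointer chasing as \cite{AS26} do. We compare the real transcript with an ideal
one in which pass $r$ depends only on the first $r$ levels. Two information
inequalities control one block at a time, and a hybrid argument adds up the
errors. For the task of finding a cover, we end the chain with a few elements
that the algorithm cannot locate, in the spirit of the Trap problem of
\cite{AKL16}. Unlike \cite{AKL16}, we do not require the algorithm to say which
set covers each element.

\section{Streaming Algorithm}\label{sec:alg}

\subsection{Algorithm}

The algorithm \alg{} is shown in Figure~\ref{fig:alg}. It makes $a\ge0$
\emph{pruning} iterations, followed by $t$ \emph{sampling} iterations, where
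$1\le t\le\log n$. The parameter $\beta>0$ limits the number of large sets taken
in an iteration, and $\sigma>0$ is the progress made by a sampling iteration. The
variable $N$ is an upper bound on the number of uncovered elements.

As in \cite{HIMV16}, we use an offline solver that runs in near-linear space and
has approximation factor $\rho$. Exhaustive search gives $\rho=1$, and the greedy
algorithm gives $\rho=1+\ln n$ in polynomial time. A \emph{$\theta$-sample} of a
set keeps each of its elements independently with probability $\theta$.

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\begin{tabbing}
\quad\=\quad\=\quad\=\quad\=\quad\=\kill
\underline{\alg$(\cF,a,t,\beta,\sigma)$:}\\[2pt]
\textbf{for} $k\in\{1,2,4,\dots,2^{\lceil\log n\rceil}\}$, run in parallel:\\
\>$\sol\gets\emptyset$,\quad $V\gets[n]$,\quad $N\gets n$\\
\>\textbf{repeat} $a$ times:\qquad\texttt{// pruning}\\
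\>\>\textbf{for} $S\in\cF$:\qquad\texttt{// one pass}\\
\>\>\>\textbf{if} $|S\cap V|\ge N/(\beta k)$ \textbf{then} add $S$ to $\sol$, and set $V\gets V\setminus S$\\
\>\>$N\gets N/\beta$;\quad abort this run if $|V|>N$\\
\>\textbf{repeat} $t$ times:\qquad\texttt{// sampling}\\
\>\>$R\gets$ a $\theta$-sample of $V$, where $\theta=\min\{1,\ 8\rho k\sigma\log m/N\}$\\
\>\>\textbf{for} $S\in\cF$:\qquad\texttt{// one pass}\\
\>\>\>\textbf{if} $|S\cap V|\ge N/(\beta k)$ \textbf{then} add $S$ to $\sol$, and set $V\gets V\setminus S$\\
\>\>\>\textbf{else} store $S\cap V\cap R$; abort if its size is at least $(48\rho\sigma/\beta+7)\log m$\\
\>\>$\cC\gets$ an offline cover of $V\cap R$ by the stored sets; abort if $|\cC|>\rho k$\\
\>\>$\sol\gets\sol\cup\cC$,\quad $N\gets N/\sigma$;\quad discard the stored sets\\
\>\>unless this is the last iteration, $V\gets V\setminus\bigcup\cC$\qquad\texttt{// one pass}\\
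\textbf{return} the smallest $\sol$ among the runs that did not abort
\end{tabbing}
\end{minipage}}
\caption{The streaming algorithm.}
\label{fig:alg}
\end{figure}

\subsection{Analysis}

We use the following form of the Chernoff bound \cite[Theorem 4.4]{MU05}. If $Z$
is binomial, then
\begin{equation}\label{eq:chernoff}
  \Pr[Z\ge r]\le2^{-r}\qquad\text{for all } r\ge6\,\mathbb{E}Z.
\end{equation}

\begin{lemma}\label{lem:space}
The algorithm makes $a+2t-1$ passes and uses $\tO(m+m\sigma/\beta)$ bits.
\end{lemma}
\begin{proof}
The runs share their passes. A pruning iteration takes one pass. A sampling
iteration takes two, except for the last, which takes one. Each of the
$O(\log n)$ runs keeps $V$, $R$, $\sol$, and at most $m$ stored sets of size
$\tO(1+\sigma/\beta)$.
\end{proof}

\begin{lemma}\label{lem:sample}
Fix a sampling iteration of any run, and let $V'$ be the value of $V$ after its
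first pass. With probability at least $1-2m^{-6}$, no stored set causes an abort,
and every family of at most $\rho k$ input sets that covers $V'\cap R$ misses at
most $N/\sigma$ elements of $V'$.
\end{lemma}
\begin{proof}
The changes made to $V$ during the pass do not depend on $R$. Hence the size of a
stored set is binomial, with mean at most
$\theta N/(\beta k)\le8\rho\sigma\log m/\beta$. By \eqref{eq:chernoff}, it causes
an abort with probability at most $m^{-7}$.

For the same reason, $V'$ is independent of $R$. Consider a family that misses
more than $N/\sigma$ elements of $V'$. It cannot cover $V'\cap R$ if $\theta=1$.
Otherwise it does so with probability at most
$e^{-\theta N/\sigma}\le m^{-8\rho k}$. There are at most $m^{2\rho k}$ families
of at most $\rho k$ sets, and a union bound completes the proof.
\end{proof}

\begin{lemma}\label{lem:cover}
With probability at least $1-1/m$, the algorithm returns at most
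$(\rho t+2(a+t)\beta)\opt$ sets, and they leave at most $n/(\beta^a\sigma^t)$
elements uncovered.
\end{lemma}
\begin{proof}
Assume that the event of Lemma~\ref{lem:sample} holds in every sampling
iteration of every run. Then, in a run that has not aborted, at most $N$ elements
are uncovered after each iteration. The final value of $N$ is
$n/(\beta^a\sigma^t)$.

Consider the run with $\opt\le k<2\,\opt$. After a pruning pass, every input set
contains fewer than $N/(\beta k)$ elements of $V$, so
$|V|\le\opt\cdot N/(\beta k)\le N/\beta$. In a sampling iteration, an optimal
cover induces a cover of $V'\cap R$ by stored sets, so $|\cC|\le\rho\,\opt$. Thus
this run does not abort. Each large set that it takes removes at least
$N/(\beta k)$ of at most $N$ elements. So it takes at most
$\beta k<2\beta\,\opt$ large sets per iteration.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $1\le t\le\log n$, $p\ge2t-1$ and $\beta>0$, and put
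$\alpha=\rho t+2(p+1)\beta$. In $p$ passes, and with probability at least
$1-1/m$, one can
\begin{enumerate}
\item[(i)] find an $\alpha$-approximate cover using
$\tO\bigl(m+m\beta(n/\beta^{p+1})^{1/t}\bigr)$ bits;
\item[(ii)] estimate $\opt$ within $\alpha$ using
$\tO\bigl(m+m\beta(n/\beta^{p+2})^{1/t}\bigr)$ bits.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $a=p+1-2t$, so that $a+t\le p$, and apply Lemmas~\ref{lem:space}
and~\ref{lem:cover}. For (i), take $\sigma=(2n/\beta^a)^{1/t}$. Then no element
is left uncovered, and $\sigma/\beta=\beta(2n/\beta^{p+1})^{1/t}$. For (ii), take
$\sigma=(n/\beta^{a+1})^{1/t}$, so that
$\sigma/\beta=\beta(n/\beta^{p+2})^{1/t}$. At most $\beta$ elements are left, and
each can be covered by one more set. Hence $|\sol|+\beta$ lies in
$[\opt,\alpha\cdot\opt]$.
\end{proof}

\begin{remark}
Take $t=1/\delta$ and $p=2t-1$. For every $\alpha\ge2\rho/\delta$, we get an
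$\alpha$-approximation in $2/\delta-1$ passes and $\tO(m+mn^\delta/\alpha)$
space. With the greedy solver, the algorithm runs in polynomial time.
\end{remark}

\section{Lower Bound for Multiple Passes}\label{sec:lower}

In this section we prove that Theorem~\ref{thm:upper} is optimal. The lower bound
holds even if the sets arrive in the same order in every pass.

\begin{theorem}\label{thm:lower}
Let $p\ge1$ and $\alpha\ge1$, and put $t=\lceil p/2\rceil$ and $A=10^4\alpha p$.
Suppose that $m\ge n\ge3A^{p+1}\log m$. A $p$-pass algorithm that
\begin{enumerate}
\item[(i)] finds an $\alpha$-approximate cover needs
$\displaystyle\Omega\Bigl(\frac{mA}{p^4}\Bigl(\frac{n}{A^{p+1}\log m}\Bigr)^{1/t}\Bigr)$ bits;
\item[(ii)] estimates $\opt$ within $\alpha$ needs
$\displaystyle\Omega\Bigl(\frac{mA}{p^4}\min\{x,x^{1/t}\}\Bigr)$ bits, where
$\displaystyle x=\frac{n}{3A^{p+2}\log m}$.
\end{enumerate}
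\end{theorem}

\subsection{The hard instance}

Put
\[
  \mu=2/A,\qquad K=\lfloor20\alpha p\rfloor,\qquad M=\lfloor(m-1)/(p+1)\rfloor .
\]
By a \emph{random set} we mean a $\mu$-sample of $[n]$. The instance depends on
rates $\theta_1,\dots,\theta_{p+1}\in[0,\mu/2]$, which we choose in
Section~\ref{sec:proof}.

\mypar{Hidden variables.}
Let $U_0=[n]$, and let $U_j$ be a $\theta_j$-sample of $U_{j-1}$ for
$1\le j\le p+1$. Choose indices $i_2,\dots,i_{p+1}$ uniformly and independently
from $[M]$. We write
\[
  W_\ell=(U_1,\dots,U_\ell,\ i_2,\dots,i_{\ell+1})\quad(0\le\ell\le p),
  \qquad W=(W_p,U_{p+1}).
\]
Thus $W_0$ is empty, and $W_\ell$ includes the index $i_{\ell+1}$ but not the set
$U_{\ell+1}$.

\mypar{Inputs.}
There are $p+1$ players, whose inputs are independent given $W$. Player $1$ holds
the single \emph{planted} set $X_1=U_0\setminus U_1$. For $j\ge2$, player $j$
holds a list $X_j=(X_{j,1},\dots,X_{j,M})$. The sets $X_{j,i}$ with $i\ne i_j$
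are independent random sets. The \emph{planted} set $X_{j,i_j}$ contains each
element $e$ independently with probability
\begin{equation}\label{eq:planted}
\begin{cases}
\mu & \text{if } e\notin U_{j-2},\\
\nu_j & \text{if } e\in U_{j-2}\setminus U_{j-1},\\
1 & \text{if } e\in U_{j-1}\setminus U_j,\\
0 & \text{if } e\in U_j,
\end{cases}
\qquad\text{where}\quad
\theta_{j-1}(1-\theta_j)+(1-\theta_{j-1})\nu_j=\mu .
\end{equation}
Since $\theta_{j-1}\le\mu/2$ and $1-\theta_j\ge\mu$, we have
\begin{equation}\label{eq:nu}
  \mu/2\le(1-\theta_{j-1})\nu_j\qquad\text{and}\qquad \nu_j\le\mu\le1/2 .
\end{equation}
The choice of $\nu_j$ makes every element of $U_{j-2}$ belong to the planted set
with overall probability $\mu$. This gives the following.

\begin{observation}\label{obs:null}
Let $0\le\ell\le j-2$. Conditioned on $W_\ell$ and $i_j$, the list $X_j$ consists
of $M$ independent random sets.
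\end{observation}

\mypar{The stream.}
We add $M$ independent random sets, called \emph{decoys}. The first $2M$
positions of the stream hold the decoys, in $M$ uniformly chosen positions, and
the list $X_{p+1}$, in the other $M$. Then come $X_p,X_{p-1},\dots,X_1$, followed
by empty sets to bring the total to $m$. We call this distribution $\cD$. The
distribution $\cD_0$ is the same, except that player $p+1$ has no planted set and
holds $M$ independent random sets.

The planted set of player $j$ contains $U_{j-1}\setminus U_j$ and avoids $U_j$.
So under $\cD$, the union of the $p+1$ planted sets is $[n]\setminus U_{p+1}$.
The next lemma says that the other sets are of little use.

\begin{lemma}\label{lem:good}
Suppose that $u=n\theta_1\cdots\theta_p$ is at least $3A\log m$. Under either
distribution, the following hold together with probability at least $0.99$: the
stream contains a cover; $|U_p|\ge u/2$; and any $K$ or fewer non-planted sets
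cover fewer than $u/30$ elements of $U_p$.
\end{lemma}
\begin{proof}
As $u\le n/A$, we have $m\ge n\ge3A^2\log m$. Hence $M\ge m/(4p)$ and
$\mu M\ge10^4\log m$. The decoys therefore fail to cover $[n]$ with probability
at most $ne^{-\mu M}\le m^{-100}$. The size of $U_p$ is binomial with mean $u$,
so it is below $u/2$ with probability at most $e^{-u/8}$.

Fix the positions of the planted sets, and fix at most $K$ other positions. The
number of elements of $U_p$ covered by the sets in these positions is binomial,
with mean at most $K\mu u\le u/250$. By \eqref{eq:chernoff}, it reaches $u/30$
with probability at most $2^{-u/30}\le m^{-1000\alpha p}$. There are at most
$m^{2K}\le m^{40\alpha p}$ choices of positions.
\end{proof}

\mypar{Protocols.}
A $p$-pass algorithm with $s$ bits of memory gives a blackboard protocol with $p$
rounds. In each round the players speak in the order $p+1,p,\dots,1$. Each runs
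the algorithm on its part of the stream and writes down the $s$-bit state. The
algorithm's coins, the decoys and their positions form the public randomness $R$,
which is independent of $W$ and of the inputs. The output is a function of $R$
and the transcript. In the next two subsections $R$ is fixed, so the protocol is
deterministic.

\subsection{What one player can reveal}

We measure mutual information in bits, and write $\tv$ for total variation
distance. By Pinsker's inequality, the law of a pair $(Y,Z)$ is within distance
$\sqrt{I(Y;Z)/2}$ of the product of its marginals \cite{CT06}. We start with a
standard inequality of Shearer type.

\begin{lemma}\label{lem:erase}
Let $Y_1,\dots,Y_n$ be independent bits, and let $\Pi$ be a random variable. Let
$D\subseteq[n]$ be independent of $(Y,\Pi)$, with $\Pr[e\in D]\le\eta$ for all
$e$. Then $I(\Pi;Y_D\mid D)\le\eta\, I(\Pi;Y)$.
\end{lemma}
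\begin{proof}
For $T\subseteq[e-1]$, independence gives
$I(\Pi;Y_e\mid Y_T)=I(\Pi,Y_T;Y_e)\le I(\Pi;Y_e\mid Y_{<e})$. By the chain rule,
$I(\Pi;Y_D\mid D)\le\sum_e\Pr[e\in D]\,I(\Pi;Y_e\mid Y_{<e})\le\eta\,I(\Pi;Y)$.
\end{proof}

The next two lemmas share the following setting. The inputs are drawn from $\cD$.
We fix a player $j\ge2$ and condition on a value of $W_\ell$, for some
$0\le\ell\le j-2$. The variable $\Pi$ is a function of $X_j$ and of fresh
randomness, and $I(\Pi;X_j)\le C$.

By Observation~\ref{obs:null}, the pair $(\Pi,X_j)$ is independent of $i_j$, and
the sets in $X_j$ are independent of each other. So the numbers
$c_i=I(\Pi;X_{j,i})$ satisfy $\sum_ic_i\le C$. In both proofs we first condition
on $i_j=i$, and write $Y\in\{0,1\}^n$ for the indicator vector of $X_{j,i}$. Then
$I(\Pi;Y)=c_i$, and $\Pi$ is independent of $W$ given $Y$.

\begin{lemma}\label{lem:early}
The law of $(\Pi,W)$ is within distance
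$\sqrt{\theta_{\ell+1}\cdots\theta_{j-1}\,C/(\mu M)}$ of the product of its
marginals.
\end{lemma}
\begin{proof}
Let $\lambda_e$ be the largest $h$ with $e\in U_h$. The pairs $(Y_e,\lambda_e)$
are independent, and $\lambda_e$ is already fixed for $e\notin U_\ell$. Let
$e\in U_\ell$. A value $h$ of $\lambda_e$ is more likely given $Y_e=1$ than given
$Y_e=0$ only if $\Pr[Y_e=1\mid\lambda_e=h]>\mu$. By \eqref{eq:planted} and
\eqref{eq:nu}, this happens only for $h=j-1$. So the distance $\eta$ between the
two conditional laws of $\lambda_e$ satisfies
\[
  \eta\le\Pr[\lambda_e=j-1\mid Y_e=1]\le\theta_{\ell+1}\cdots\theta_{j-1}/\mu .
\]
We can write the law of $\lambda_e$ given $Y_e=b$ as $(1-\eta)\xi+\eta\xi_b$,
where the distribution $\xi$ does not depend on $b$.

Thus $\lambda$ can be generated as follows. Take an $\eta$-sample $D$ of
$U_\ell$, independent of $(Y,\Pi)$. Draw $\lambda_e$ from $\xi_{Y_e}$ if
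$e\in D$, and from $\xi$ if $e\in U_\ell\setminus D$. Data processing and
Lemma~\ref{lem:erase} give $I(\Pi;\lambda)\le I(\Pi;Y_D\mid D)\le\eta c_i$.

Now average over $i$. Since $\Pi$ is independent of $i_j$, and the other indices
are independent of $(\Pi,i_j,\lambda)$, we get $I(\Pi;W)\le\eta C/M$. Pinsker's
inequality finishes the proof.
\end{proof}

The second lemma is what allows unequal rates. With $\ell=j-2$, the message may
well reveal part of $U_{j-1}$. Even so, it says almost nothing about where $U_j$
lies inside $U_{j-1}$.

\begin{lemma}\label{lem:late}
Let $\ell=j-2$, and let $U_j'$ be a fresh $\theta_j$-sample of $U_{j-1}$. Then
\[
  \tv\bigl((\Pi,W_{j-1},U_j),\ (\Pi,W_{j-1},U_j')\bigr)
  \le2\sqrt{\theta_{j-1}\theta_j\,C/(\mu M)} .
\]
\end{lemma}
\begin{proof}
Let $D$ be the symmetric difference of $U_j$ and $U'_j$. By \eqref{eq:planted},
$Y$ is $0$ on $U_j\setminus U_j'$ and $1$ on $U_j'\setminus U_j$. So for
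$e\in U_{j-2}$ and $b\in\{0,1\}$,
\[
  \Pr[e\in D,\ Y_e=b]=d,\qquad\text{where } d=\theta_{j-1}\theta_j(1-\theta_j).
\]
We hide $D$ inside a larger set on which $Y$ is also unbiased. By \eqref{eq:nu},
$\Pr[e\notin U_{j-1},\,Y_e=b]\ge\mu/2$ for both values of $b$. Using a fresh coin
for each element, with a bias that depends on $Y_e$, we can therefore select
$F\subseteq U_{j-2}\setminus U_{j-1}$ so that
\[
  \Pr[e\in F,\ Y_e=b]=\mu/2\qquad(e\in U_{j-2},\ b\in\{0,1\}).
\]
Let $G=D\cup F$. Let $Z$ consist of $G$ together with the restrictions of $Y$,
$U_{j-1}$ and $U_j$ to the complement of $G$.

Different elements behave independently. Hence, given $Z$, the bits $Y_G$ are
independent and uniform, and $D$ is an $\eta$-sample of $G$ independent of $Y$,
where
\[
  \eta=\frac{d}{d+\mu/2}\le\frac{2\theta_{j-1}\theta_j}{\mu}.
\]
Since $\Pi$ is independent of $(Z,D)$ given $Y$, the set $D$ is independent of
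$(Y,\Pi)$ given $Z$. Lemma~\ref{lem:erase}, applied for each value of $Z$, yields
\[
  I(\Pi;Y_D\mid Z,D)\le\eta\,I(\Pi;Y\mid Z)\le\eta\,I(\Pi;Y,Z)=\eta c_i .
\]
By Pinsker's inequality, replacing $Y_D$ by fresh uniform bits changes the law of
$(\Pi,Z,D,Y_D)$ by at most $\sqrt{\eta c_i/2}$. The resulting law is invariant
under flipping all these bits. Writing $\overline{Y}_D$ for the flipped vector,
we conclude that
\[
  \tv\bigl((\Pi,Z,D,Y_D),\ (\Pi,Z,D,\overline{Y}_D)\bigr)\le\sqrt{2\eta c_i}.
\]
The pair $(U_{j-1},U_j)$ is a function of $(Z,D,Y_D)$, because $U_{j-1}\cap G=D$
and $U_j\cap G=\{e\in D:Y_e=0\}$. The same function maps $(Z,D,\overline{Y}_D)$
to $(U_{j-1},U_j')$. Averaging over $i$, the distance in the lemma is at most
$\sqrt{2\eta C/M}$, by concavity of the square root.
\end{proof}

\subsection{What the protocol can reveal}

To combine these lemmas we let the players deviate from the protocol. A
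\emph{strategy} for a player specifies the distribution of its next message as a
function of $W$ and the transcript so far. One strategy per player determines a
joint law for $W$ and the full transcript $\Pi$.

\begin{lemma}\label{lem:hybrid}
Give each player a real and an ideal strategy. Let $P$ be the law of $(W,\Pi)$
when all players are real, $Q$ the law when all are ideal, and $Q_j$ the law when
only player $j$ is real. Then $\tv(P,Q)\le\sum_j\tv(Q_j,Q)$.
\end{lemma}
\begin{proof}
Fix a value $(w,\pi)$. Let $a_j$ and $b_j$ be the products of the probabilities
that the real and the ideal strategy assign to the messages of player $j$ in
$\pi$. Then $P(w,\pi)=\Pr[W=w]\prod_ja_j$, and similarly for $Q$ and $Q_j$. We
have
\[
  \Bigl(\prod_jb_j-\prod_ja_j\Bigr)_+
  \le\prod_jb_j-\prod_j\min\{a_j,b_j\}
  \le\sum_j(b_j-a_j)_+\prod_{h\ne j}b_h ,
\]
where the second step is by telescoping. Multiply by $\Pr[W=w]$ and sum over
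$(w,\pi)$.
\end{proof}

\begin{lemma}\label{lem:main}
Suppose that $\theta_{j-1}\theta_j\le\gamma$ for $2\le j\le p+1$, and put
$\Delta=3p\sqrt{\gamma ps/(\mu M)}$. The transcript $\Pi$ of any deterministic
$p$-round protocol with $s$-bit messages has the following properties.
\begin{enumerate}
\item[(i)] Under $\cD$, if $U'_{p+1}$ is a fresh $\theta_{p+1}$-sample of $U_p$,
then
\[
  \tv\bigl((\Pi,W_p,U_{p+1}),\ (\Pi,W_p,U_{p+1}')\bigr)\le2\Delta.
\]
\item[(ii)] If also $\theta_p\le\gamma$, then the laws of $\Pi$ under $\cD$ and
$\cD_0$ are within distance $2\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa$ be a distribution on the inputs of a player. The player
\emph{follows $\kappa$} in a turn if it draws an input from $\kappa$, conditioned
on being consistent with its earlier messages, and then writes what the protocol
prescribes for that input. If the condition has probability zero, it writes a
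fixed message. Following the same $\kappa$ in all turns up to some point is
equivalent to drawing one input from $\kappa$ at the start and keeping it until
that point.

The real player $j$ always follows the law of $X_j$ given $W$. As the inputs are
independent given $W$, the law $P$ is the true law of $(W,\Pi)$. \emph{The ideal
player $j$ follows, in round $r$, the law of $X_j$ given $W_r$.} There are three
cases.
\begin{itemize}
\item For $r\le j-2$, this is the law $\kappa_0$ of $M$ independent random sets,
by Observation~\ref{obs:null}.
\item For $r=j-1$, it is the law of $X_j$ given $W_{j-1}$.
\item For $r\ge j$, it is the law that the real player follows.
\end{itemize}
In particular $Q_1=Q$.

Fix $j\ge2$ and a round $r\le j-1$. Let $\Pi^r$ be the prefix of the transcript
that ends with the turn of player $j$ in round $r$, and suppose that the other
players are ideal. Their strategies in this prefix depend on $W$ only through
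$W_{r-1}$. This is clear for rounds before $r$. In round $r$, only players
$h>j\ge r+1$ have spoken, and they follow $\kappa_0$.

Therefore, once $W_{r-1}$ is fixed, if player $j$ runs the protocol on an input
$z$, then $\Pi^r=\Phi_r(z,\omega)$ for a function $\Phi_r$, where $\omega$
denotes the fresh coins of the other players. For fixed $\omega$, the prefix is
determined by the at most $ps$ bits that player $j$ writes. Hence
\[
  I(\Phi_r(X_j,\omega);X_j)\le I(\Phi_r(X_j,\omega);X_j\mid\omega)\le ps .
\]
So Lemmas~\ref{lem:early} and~\ref{lem:late} apply to $\Phi_r(X_j,\omega)$, with
$\ell=r-1$ and $C=ps$.

Let $Q_j'$ be the law obtained when the other players are ideal, and player $j$
follows the law of $X_j$ given $W_{j-1}$ in rounds $1,\dots,j-1$ and is real
afterwards. We compare $Q_j$ with $Q$ in two steps.

\smallskip\noindent\emph{From $Q_j$ to $Q'_j$.}
Take $r=j-1$ and fix $W_{j-2}$. The two processes use the same strategies after
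$\Pi^r$, so it suffices to compare the laws of $(\Pi^r,W)$. In both, the rest of
$W$ is generated from $(W_{j-1},U_j)$ in the same way, independently of $\Pi^r$.
The triple $(\Pi^r,W_{j-1},U_j)$ is distributed as
$(\Phi_r(X_j,\omega),W_{j-1},U_j)$ under $Q_j$, and as
$(\Phi_r(X_j,\omega),W_{j-1},U_j')$ under $Q'_j$. By Lemma~\ref{lem:late},
\[
  \tv(Q_j,Q_j')\le2\sqrt{\gamma ps/(\mu M)}.
\]

\smallskip\noindent\emph{From $Q'_j$ to $Q$.}
These are equal if $j=2$. Otherwise take $r=j-2$ and fix $W_{j-3}$. Again the
strategies agree after $\Pi^r$. In both processes, the rest of $W$ is generated
from $W_{j-1}$ in the same way, independently of $\Pi^r$. Under $Q_j'$, the pair
$(\Pi^r,W_{j-1})$ is distributed as $(\Phi_r(X_j,\omega),W_{j-1})$. Under $Q$,
its law is the product of the same two marginals, by
Observation~\ref{obs:null}. By Lemma~\ref{lem:early} with $\ell=j-3$,
\[
  \tv(Q_j',Q)\le\sqrt{\theta_{j-2}\theta_{j-1}\,ps/(\mu M)}\le\sqrt{\gamma ps/(\mu M)}.
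\]

Lemma~\ref{lem:hybrid} now gives $\tv(P,Q)\le\Delta$. All ideal strategies depend
only on $W_p$, so $Q$ is unchanged when $U_{p+1}$ is replaced by a fresh sample
of $U_p$. This proves (i).

For (ii), redefine the ideal player $p+1$ to follow $\kappa_0$ in all $p$ rounds.
The bounds for players $j\le p$ hold as before, and these players have the same
real strategies under $\cD$ and $\cD_0$. Under $\cD_0$, the real player $p+1$
equals the ideal one. Under $\cD$, take $j=p+1$ and $r=p$, and fix $W_{p-1}$. The
law of $(\Pi^r,W)$ under $Q$ is the product of its marginals under $Q_{p+1}$, and
the strategies agree after $\Pi^r$. So Lemma~\ref{lem:early} with $\ell=p-1$
gives $\tv(Q_{p+1},Q)\le\sqrt{\theta_p\,ps/(\mu M)}$. Thus the true laws of
$(W,\Pi)$ under $\cD$ and $\cD_0$ are both within $\Delta$ of the same $Q$.
\end{proof}

\subsection{Choosing the rates}\label{sec:proof}

In both parts of Theorem~\ref{thm:lower} we take $\gamma=1/(AB)$ for a suitable
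$B\ge1$. Then $\Delta=3p\sqrt{ps/(2BM)}$. Since $M\ge m/(4p)$,
\begin{equation}\label{eq:final}
  \Delta\ge0.09\qquad\text{implies}\qquad s=\Omega(mB/p^4).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Let $B=A\bigl(n/(3A^{p+1}\log m)\bigr)^{1/t}$, so that $B\ge A$. For
$1\le j\le p+1$, set $\theta_j=1/A$ if $j$ is odd and $\theta_j=1/B$ if $j$ is
even. Then divide $\theta_{p+1}$ by $\log m$. Consecutive rates have product at
most $\gamma$. Exactly $t$ of the indices are even, so
\[
  n\theta_1\cdots\theta_{p+1}=3\qquad\text{and}\qquad u=3/\theta_{p+1}\ge3A\log m .
\]
Run the algorithm on $\cD$. Let $H$ be the union of those output sets that are
decoys or belong to players $1,\dots,p$. If the output is not a list of at most
$K$ indices, let $H=\emptyset$. We bound the probability that $H$ meets $U_{p+1}$
from both sides.

\smallskip\noindent\emph{From below.}
The size of $U_{p+1}$ is binomial with mean $3$. It is zero with probability at
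most $e^{-3}<0.05$, and at least $18$ with probability at most $2^{-18}$. If the
stream contains a cover and $|U_{p+1}|\le17$, then $\opt\le p+18$, and so
$\alpha\cdot\opt\le K$. Let $E$ be the event that $U_{p+1}\ne\emptyset$ and the
output is a cover with at most $K$ sets. By Lemma~\ref{lem:good},
\[
  \Pr[E]\ge2/3-0.01-0.05-2^{-18}>0.6 .
\]
Condition on the stream, the sets $U_j$, the positions of the planted sets, and
the algorithm's coins. These determine the output and whether $E$ holds. The
non-planted sets of player $p+1$ and the decoys are independent and identically
distributed. So under this conditioning, the decoys occupy a uniformly random $M$
of the $2M-1$ non-planted positions among the first $2M$.

If $E$ holds, fix an output set that meets $U_{p+1}$. It is not planted. Either
it belongs to one of the players $2,\dots,p$, or it lies in the first $2M$
positions and is a decoy with conditional probability more than $1/2$. Hence
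$\Pr[H\cap U_{p+1}\ne\emptyset]\ge0.3$.

\smallskip\noindent\emph{From above.}
Given $(R,W,\Pi)$, the inputs are still independent. Each $X_j$ has its law given
$W$, conditioned on being consistent with $\Pi$. For $j\le p$, this law depends
on $W$ only through $W_p$. The output and the decoys are determined by $(R,\Pi)$.
Therefore $H$ is independent of $(U_{p+1},U'_{p+1})$ given $(R,\Pi,W_p)$.
Applying Lemma~\ref{lem:main}(i) for each value of $R$, we get
\[
  \Pr[H\cap U_{p+1}\ne\emptyset]\le\Pr[H\cap U'_{p+1}\ne\emptyset]+2\Delta .
\]
The planted sets of players $1,\dots,p$ avoid $U_p$. So Lemma~\ref{lem:good}
gives $|H\cap U_p|<u/30$ with probability at least $0.99$. As $U_{p+1}'$ is a
fresh sample of $U_p$,
\[
  \Pr[H\cap U'_{p+1}\ne\emptyset]\le0.01+\theta_{p+1}u/30=0.11 .
\]

Together the two bounds give $2\Delta\ge0.19$, and \eqref{eq:final} completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
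Let $B=A\min\{x,x^{1/t}\}$. The hypothesis gives $x\ge1/A$, so $B\ge1$. Set
$\theta_{p+1}=0$ and $\theta_p=1/(AB)=\gamma$. For $j<p$, set $\theta_j=1/A$ if
$j$ is odd and $\theta_j=1/\max\{A,B\}$ if $j$ is even. Consecutive rates have
product at most $\gamma$. There are $t-1$ even indices below $p$, so
\[
  u=\frac{n}{A^{p+1}\,(B/A)\max\{1,B/A\}^{t-1}}=\frac{n}{A^{p+1}x}=3A\log m .
\]
Under $\cD$, the planted sets form a cover. Thus the estimate is at most
$\alpha(p+1)\le K$ with probability at least $2/3$. Under $\cD_0$, no planted set
meets $U_p$. By Lemma~\ref{lem:good}, with probability at least $0.99$ a cover
exists and $\opt>K$. Thus the estimate is at most $K$ with probability at most
$0.34$. Lemma~\ref{lem:main}(ii), averaged over $R$, gives $2\Delta\ge0.3$. Now
apply \eqref{eq:final}.
\end{proof}

We can now put the two sides together.

\begin{theorem}\label{thm:tight}
Let $m\ge n$, $t=\lceil p/2\rceil$, $y=n/\alpha^{p+1}$ and $c=10^{-5}$. Suppose
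that
\[
  t+1\le\alpha\le\frac cp\Bigl(\frac n{\log m}\Bigr)^{1/(p+1)} .
\]
\begin{enumerate}
\item[(i)] The $p$-pass space complexity of finding an $\alpha$-approximate cover
is $\tTh(m\alpha y^{1/t})$.
\item[(ii)] If moreover $p=O(1)$ or $\alpha\le\frac cp(n/\log m)^{1/(p+2)}$, then
the $p$-pass space complexity of estimating $\opt$ within $\alpha$ is
$\tTh\bigl(m\min\{y,\ \alpha(y/\alpha)^{1/t}\}\bigr)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The hypothesis implies $n\ge3A^{p+1}\log m$, and hence $p\le\log n$. So
Theorem~\ref{thm:lower} applies. We compare it with Theorem~\ref{thm:upper} for
$\rho=1$ and $\beta=(\alpha-t)/(2p+2)$. Since $\alpha/(8p^2)\le\beta\le\alpha$,
both $\beta$ and $A$ are within a factor $O(p^2)$ of $\alpha$. Since
$(p+2)/t\le4$, replacing them by $\alpha$ in the expressions with exponent $1/t$
changes these by a factor $p^{O(1)}$, which is polylogarithmic. The additive term
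$m$ is absorbed because $y\ge1$.

This proves (i). It also proves (ii) when
$\alpha\le\frac cp(n/\log m)^{1/(p+2)}$, because then $x\ge1$ and $y\ge\alpha$,
and both minima are attained by the term with exponent $1/t$. If $p=O(1)$, then
$\beta$ and $A$ are $\Theta(\alpha)$. Theorem~\ref{thm:upper}(ii) with a single
sampling iteration gives the additional upper bound $\tO(my)$. The smaller of the
two upper bounds matches Theorem~\ref{thm:lower}(ii).
\end{proof}

\section{Lower Bound for Small Approximation Factors}\label{sec:small}

When $\alpha<\lceil p/2\rceil+1$, the number of sampling iterations is limited by
the approximation factor. Assadi \cite{Ass17} proved a lower bound of
$\tOm(mn^{1/\alpha}/p)$ in this regime. We use a variant of his instance, with a
closer count of its gap, to replace $1/\alpha$ by $1/\lfloor\alpha\rfloor$.

The reduction is from the Tribes problem. Alice and Bob hold matrices
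$x,z\in\{0,1\}^{M\times L}$, where $M,L\ge2$, and must compute
\[
  \mathrm{Tribes}(x,z)=\bigwedge_{i\in[M]}\ \bigvee_{b\in[L]}(x_{i,b}\wedge z_{i,b}).
\]
Every randomized protocol for this problem with constant error below $1/2$
communicates $\Omega(ML)$ bits, regardless of the number of rounds. This is due
to Jayram, Kumar and Sivakumar \cite{JKS03}; see \cite{JKR09,LS10} for arbitrary
fan-ins.

\begin{theorem}\label{thm:small}
Let $q\ge1$ be an integer, and let $m\ge n\ge30q\,9^q\log m$.
\begin{enumerate}
\item[(i)] For $0<\eps<1$, a $(q+\eps)$-approximate cover can be found in $2q-1$
passes using $\tO(mn^{1/q}/\eps)$ bits.
\item[(ii)] For $1\le\alpha<q+1$, a $p$-pass algorithm that estimates $\opt$
within $\alpha$ needs $\Omega\bigl(\frac mp(n/(q\log m))^{1/q}\bigr)$ bits. The
same holds for finding a cover.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is Theorem~\ref{thm:upper}(i) with $\rho=1$, $t=q$, $p=2q-1$ and
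$\beta=\eps/(4q)$.

For (ii), let $M=\lfloor m/2\rfloor$ and
$L=\lfloor\frac13(n/(30q\log m))^{1/q}\rfloor$, so that $L\ge3$. Using public
coins, draw independent labels $h_i(e)$ for $i\in[M]$ and $e\in[n]$. A label is
$\mathsf{alice}$ with probability $1/3$, $\mathsf{bob}$ with probability $1/3$,
and a uniform element of $[L]$ otherwise. Alice and Bob form the sets
\begin{align*}
  S_i&=\{e: h_i(e)=\mathsf{alice},\text{ or } h_i(e)=b\in[L]\text{ and }x_{i,b}=0\},\\
  T_i&=\{e: h_i(e)=\mathsf{bob},\text{ or } h_i(e)=b\in[L]\text{ and }z_{i,b}=0\},
\end{align*}
and add an empty set if $m$ is odd. These sets cover $[n]$, except with
probability at most $n3^{-M}$.

If $\mathrm{Tribes}(x,z)=0$, then $S_i\cup T_i=[n]$ for some $i$, so $\opt\le2$.
Otherwise, for every $i$, a given element is missed by $S_i\cup T_i$ with
probability at least $1/(3L)$. It is missed by $S_i$ with probability at least
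$1/3$, and likewise for $T_i$. A family of at most $2q+1$ sets consists of
$g\le q$ pairs $\{S_i,T_i\}$ and at most $2q+1-2g$ unpaired sets. As $3L\ge9$, it
misses each element independently with probability at least
\[
  (3L)^{-g}\,3^{-(2q+1-2g)}\ge\tfrac13(3L)^{-q}\ge\frac{10q\log m}{n}.
\]
So it is a cover with probability at most $m^{-10q}$. There are at most $m^{6q}$
such families, and hence $\opt\ge2q+2$ with probability at least $1-m^{-4}$.

Since $2\alpha<2q+2$, an estimate within $\alpha$ distinguishes the two cases. An
algorithm with $s$ bits of memory thus gives a protocol for Tribes with $2ps$
bits of communication and error below $0.4$. Therefore $s=\Omega(ML/p)$. Finally,
the size of an $\alpha$-approximate cover is itself an estimate within $\alpha$.
\end{proof}

Fix $p$ and a non-integer $\alpha>1$, and let $m$ be polynomial in $n$. If
$\lfloor\alpha\rfloor\le\lceil p/2\rceil$, then Theorem~\ref{thm:small} applies
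with $q=\lfloor\alpha\rfloor$. Otherwise Theorem~\ref{thm:tight} applies. In both
cases, finding and estimating have space complexity
$\tTh\bigl(mn^{1/\min\{\lfloor\alpha\rfloor,\lceil p/2\rceil\}}\bigr)$.

\end{document}
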